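\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\qand}{\quad\textrm{and}\quad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Joining rigidity for finite entropy actions of Kazhdan groups}
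\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the joinings of arbitrary finite entropy pmp actions of lcsc groups with Property (T). Every ergodic joining is, up to compact extensions, relatively independent over a common factor. Centralizers are locally compact, and a weakly mixing action has a non-trivial pairwise independent self-joining only if it is related to an affine action on compact abelian groups. The results apply to all $C^1$-actions on compact manifolds and to hulls of Delone sets of polynomial complexity.
\end{abstract}

\keywords{Joinings, Property (T), entropy, cross sections}
\subjclass[2020]{Primary: 37A15; Secondary: 37A35, 22D55, 52C23}

\maketitle

\section{Introduction}

Let $G$ be a locally compact second countable (lcsc) group. By a \emph{$G$-space} we mean a standard probability space with a probability measure preserving (pmp) action of $G$. A \emph{joining} of two $G$-spaces is an invariant measure on their product with the given marginals, and the spaces are \emph{disjoint} if the product measure is their only joining. Every common factor gives rise to a joining, namely the relatively independent one. Furstenberg \cite{F67} asked whether systems without a common factor must be disjoint. Rudolph \cite{Ru} showed that they need not be, and for general systems there is no classification of joinings.

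The model for a positive result is Ratner's joinings theorem \cite{Ra83,Ra91}, which describes the joinings of unipotent flows on homogeneous spaces in terms of common quotients, up to passing to covers. Its proof, and the proofs of its extensions (see e.g.\ \cite{DKW,EM}), depend on knowing precisely how nearby orbits diverge. In this article we show that for groups with Kazhdan's Property (T) no such knowledge is needed. The measure theoretic form of Ratner's theorem holds for \emph{every} action of finite entropy.

\subsection{A motivating example}\label{SecMotivation}

Bj\"orklund, Hartnick and Karasik \cite{BHK} construct joinings from cross sections. If two $G$-spaces have commensurable cross sections, then the pairs of points whose return time sets intersect carry a finite invariant measure, the \emph{intersection measure}, which in the ergodic case is a multiple of a joining. Their examples come from approximate lattices, and they regard the resulting multiple transverse recurrence as an arithmetic phenomenon. This suggests the converse problem: if an aperiodic point set is correlated with another system, which structure must the two have in common?

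Let $G$ be a connected non-compact simple Lie group with finite center and Property (T), for instance $\SL_n(\bR)$ with $n\geq 3$. Let $B_R$ be the ball of radius $R$ around $e$ for a right-invariant Riemannian metric. Let $P_o\subset G$ be a \emph{Delone set}, i.e.\ $e$ is isolated in $P_oP_o^{-1}$ and $G=LP_o$ for some compact set $L$. We say that $P_o$ has \emph{polynomial complexity} if the number of patches $P_ox^{-1}\cap B_R$ with $x\in P_o$ is bounded by a polynomial in the volume of $B_R$. The \emph{hull} $\Omega_{P_o}$ is the orbit closure of $P_o$ in the Chabauty--Fell topology under the action $g.P=Pg^{-1}$.

\begin{theorem}[Joinings of hulls]\label{ThmHull}
Let $P_o$ have polynomial complexity, let $\mu$ be an ergodic invariant probability measure on its hull, and let $Y$ be any ergodic $G$-space. Then either $(\Omega_{P_o},\mu)$ and $Y$ are disjoint, or they have ergodic compact extensions with a non-trivial common factor. Every ergodic joining of the two spaces is the image of a relatively independent joining of such extensions.
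\end{theorem}

Here an extension is \emph{compact} if it is a skew product whose fiber is a homogeneous space of a compact group.

\subsection{A general setting}

From now on $G$ is an arbitrary non-compact lcsc group with Property (T). We measure entropy along a \emph{driving measure} $p$, which is a probability measure on $G$ of one of the following two kinds.
\begin{itemize}
\item[(RW)] $p$ has compact support, and there is $\rho<1$ such that $\|\pi(p)\|\leq\rho$ for every unitary representation $\pi$ without non-zero invariant vectors. Such measures exist by Property (T); see \cite[Chapter 6]{BHV}.
\item[(D)] $G$ is a connected simple Lie group with finite center and $p=\delta_a$, where $a\neq e$ lies in a connected $\bR$-split torus.
\end{itemize}
The \emph{entropy} $h(X)$ of a $G$-space $X$ is the fiber entropy of the random walk on $X$ with step distribution $p$ (see Subsection \ref{SecEntropy}). In case (D) this is the Kolmogorov--Sinai entropy of the transformation $a$. We say that $X$ has \emph{finite entropy} if $h(X)<\infty$ for some driving measure, which we then fix.

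Every invariant probability measure of a $C^1$-action on a compact manifold has finite entropy (Section \ref{SecApplications}). This includes actions with no known homogeneous structure, such as that of the Kazhdan group $\Aut(F_n)$, $n\geq 6$ (see \cite{KKN}), on $\operatorname{Hom}(F_n,K)$ for a compact Lie group $K$. Our main result reads as follows.

\begin{theorem}[Joining rigidity]\label{ThmMain}
Let $X$ and $Y$ be ergodic $G$-spaces, where $X$ has finite entropy, and let $\lambda$ be an ergodic joining of $X$ and $Y$. Let $\ol X$ and $\ol Y$ be the maximal compact extensions of $X$ and $Y$ inside $(X\times Y,\lambda)$. Then $\ol X$ and $\ol Y$ are relatively independent over their common factor $\ol X\cap\ol Y$.
\end{theorem}

Nothing is assumed about $Y$ beyond ergodicity. Neither Property (T) nor finiteness of the entropy can be dropped, and the compact extensions are necessary (Remark \ref{RemSharp}). For these actions we obtain the following answer to Furstenberg's question.

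\begin{corollary}[Disjointness and common factors]\label{CorDisjoint}
Let $X$ be weakly mixing of finite entropy and let $Y$ be ergodic. Then $X$ and $Y$ are not disjoint if and only if they have ergodic compact extensions with a common factor which is not a compact $G$-space.
\end{corollary}

\subsection{Factors and the internal group}

Theorem \ref{ThmMain} reduces the study of joinings to that of factors, compact extensions and isomorphisms. All three turn out to be rigid. We call a factor of $X$ \emph{closed} if it has no proper compact extension inside $X$.

\begin{theorem}[Factor rigidity]\label{ThmFactors}
There is $\kappa=\kappa(G,p)>0$ with the following property. If $X$ is ergodic and $h(X)<\infty$, then the closed factors of $X$ form a countable modular lattice of length at most $h(X)/\kappa$, and their conditional expectations commute.
\end{theorem}

A cut-and-project space $(G\times H)/\Gamma$ carries a commuting action of its locally compact internal group $H$. The next theorem attaches such a group to every action of finite entropy. We write $\Aut_G(X)$ for the Polish group of pmp automorphisms of $X$ which commute with $G$.

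\begin{theorem}[The internal group]\label{ThmInternal}
Every ergodic $G$-space $X$ is the quotient by a compact group $K<\Aut_G(\wh X)$ of an ergodic $G$-space $\wh X$ without proper ergodic compact extensions. If $X$ has finite entropy, then the following hold.
\begin{enumerate}[(i)]
\item The groups $H:=\Aut_G(\wh X)$ and $\Aut_G(X)\cong N_H(K)/K$ are locally compact.
\item The ergodic joinings of $X$ with an ergodic $G$-space $Y$ are precisely the images of the relative products $\wh X\times_W\wh Y$, where $W$ is a closed factor of $\wh X$ which is identified with a closed factor of $\wh Y$.
\end{enumerate}
\end{theorem}

In particular, the ergodic self-joinings of $X$ fall into countably many families, each parametrized by a locally compact group $\Aut_G(W)$. The family with $W=\wh X$ is the analogue of the Hecke correspondences of an arithmetic quotient.

\subsection{Joinings of higher order}

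If $G$ acts by automorphisms on a compact abelian group, then $(x,y,x+y)$ defines a joining which is pairwise independent but not independent. The problem of deciding which systems admit such joinings goes back to del Junco and Rudolph \cite{dJR}. In our setting compact abelian groups are the only source.

We call an extension $W\to B$ \emph{affine} if there is a measurable family of compact abelian groups $K_b$ of pmp automorphisms of the fibers $W_b$ such that $K_b$ acts ergodically on $W_b$ and $gK_bg^{-1}=K_{g.b}$. Each fiber is then a copy of $K_b$, and $G$ maps fibers to fibers by affine maps.

\begin{theorem}[Pairwise independent joinings]\label{ThmAffine}
For a weakly mixing $G$-space $X$ of finite entropy the following are equivalent.
\begin{enumerate}[(i)]
\item For some $r\geq 3$, the space $X$ has a pairwise independent $r$-fold self-joining other than the product measure.
\item For some ergodic $G$-space $B$, an ergodic compact extension of $B\times X$ has a factor $W\supset B$ such that $W\to B$ is affine and not compact.
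\end{enumerate}
\end{theorem}

\subsection{Establishing relative independence}

The proof of Theorem \ref{ThmMain} has three steps. First we compare the itineraries of two independent points and show that the relative entropy of an ergodic extension is either $0$ or at least $\kappa$, with the value $0$ exactly for compact extensions. The second step, which is the central one, shows that \emph{mutual information} has the same gap. In the third step we run a Markov chain back and forth across the joining. By the information gap, the chain stops losing information about its starting point after finitely many steps. This forces two consecutive powers of a positive operator to agree, so that the operator is a projection.

Several ingredients have a history. The first step adapts the estimate for walks on expanders from \cite{AKS}, and in case (D) a comparison of diagonal orbits with random walks in the spirit of \cite{EMM}. It implies that distal extensions are compact, which is a theorem of Chifan and Peterson and, independently, of Ibarluc\'ia and Tsankov (see \cite{IT}, where $G$ is countable). The use of infinitely many conditionally independent copies of a factor is standard in the theory of joinings; see \cite{LPT}. The conclusion of Theorem \ref{ThmInternal} is modelled on the simple systems of \cite{Ve,dJR}, and the construction of $\wh X$ uses a cocycle version of Wang's theorem \cite{Wa}.

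In the language of model theory, Theorem \ref{ThmMain} asserts one-basedness, and it is analogous to Hrushovski's theorem on unimodular structures \cite{Hr}. The proof of Theorem \ref{ThmAffine} borrows the strategy of the group configuration theorem (see \cite[Chapter 5]{Pi}) and an argument of Hrushovski and Pillay \cite{HP}, though it uses no results from model theory. For homogeneous actions Ratner's theorem gives more than ours, since it also identifies the common factor algebraically.

\subsection{Structure of the paper}

Section \ref{SecPrelim} collects background on extensions and entropy. Sections \ref{SecGap} and \ref{SecInfo} establish the two gaps and Theorem \ref{ThmMain}. Theorems \ref{ThmFactors} and \ref{ThmInternal} are proved in Section \ref{SecInternal}, and Theorem \ref{ThmAffine} in Section \ref{SecAffine}. Section \ref{SecApplications} contains applications to hulls, intersection measures and compact abelian groups.

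\section{Extensions and entropy}\label{SecPrelim}

This section fixes notation and lists the classical facts that we use.

\subsection{Compact and weakly mixing extensions}

Let $Z$ be an ergodic $G$-space. We identify its factors with invariant $\sigma$-algebras modulo null sets. We write $A\vee B$ for the factor generated by $A$ and $B$, and $A\perp_C B$ if $A$ and $B$ are conditionally independent given $C$. The following facts are due to Furstenberg \cite{F77} and, for lcsc groups, Zimmer \cite{Z1,Z2}; see also \cite[Chapter 9]{Gl}.

\begin{itemize}
\item[(F1)] Every factor $A$ has a largest compact extension $\ol A$ inside $Z$. Every invariant function on the relative product $Z\times_AZ$ is $\ol A\otimes\ol A$-measurable.
\item[(F2)] We have $\ol A=A$ if and only if $Z\times_AZ'$ is ergodic for every ergodic extension $Z'\to A$. In this case $A$ is \emph{closed} and $Z\to A$ is \emph{weakly mixing}.
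\item[(F3)] A cocycle over $Z$ with values in a compact metrizable group is cohomologous to a cocycle $c$ with values in a closed subgroup $K$ for which the skew product $Z\times_cK$ is ergodic.
\end{itemize}
By (F2), compositions of weakly mixing extensions are weakly mixing. Moreover, if $Z\to A$ is weakly mixing, then so is $Z\times_AZ'\to Z'$ for every ergodic $Z'\to A$. In particular, finite and countable relative powers of $Z$ over a closed factor are ergodic.

For factors $A$ and $B$, let $\Cb(A/B)$ be the factor generated by the functions $\bE(f|B)$ with $f\in L^\infty(A)$.

\begin{lemma}\label{LemCb}
Let $D=\Cb(A/B)$. Then $A\cap B\subset D\subset B$ and $A\perp_DB$. In the countable relative power of $Z$ over $B$, the copies $A_1,A_2,\dots$ of $A$ are independent given $D$, and $D\subset\bigvee_iA_i$. The last inclusion also holds in almost every ergodic component of the relative power.
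\end{lemma}

\begin{proof}
The independence statements hold because the conditional law of $A$ given $B$ is $D$-measurable. If $f\in L^\infty(A)$ has copies $f_i$, then $\frac1n\sum_{i\leq n}f_i\to\bE(f|B)$ almost surely by the law of large numbers. Apply this to a countable $L^2$-dense set of functions $f$.
\end{proof}

\subsection{Entropy}\label{SecEntropy}

Equip $\Omega=(\supp p)^{\bZ}$ with the measure $p^{\otimes\bZ}$ and the shift $\theta$, and let
\[
T:\Omega\times Z\to\Omega\times Z,\qquad T(\omega,z)=(\theta\omega,\omega_0.z).
\]
We consider $T$-invariant $\sigma$-algebras on $\Omega\times Z$ which contain the $\sigma$-algebra of $\Omega$. Each factor of $Z$ defines one, which we denote by the same letter. For a finite partition $\alpha$, let $\alpha^T$ be the smallest one which contains $\alpha$. We set
\[
h(A|B)=\sup_{\alpha}\lim_{n\to\infty}\frac1nH\Big(\bigvee_{j=0}^{n-1}T^{-j}\alpha\,\Big|\,B\Big),
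\]
where $\alpha$ runs over the finite $A$-measurable partitions. If $B$ is the trivial factor we write $h(A)$. The following properties of relative entropy are classical (see \cite{AR} and \cite[Chapters 14 and 18]{Gl}).

\begin{itemize}
\item[(E1)] $h(A\vee B|C)=h(A|C)+h(B|A\vee C)$.
\item[(E2)] $h(A|B)$ is increasing and countably subadditive in $A$, and decreasing in $B$.
\item[(E3)] If $A\perp_CB$, then $h(A|B\vee C)=h(A|C)$.
\item[(E4)] If $C\subset B$, then $h(A|B)\leq h(A|C\vee\alpha^T)+H(\alpha|B)$. If $h(A|C)<\infty$, then the first summand is arbitrarily small for suitable finite partitions $\alpha$ in $A$.
\item[(E5)] If $h(A|C)<\infty$ and $C\subset B_k\uparrow B$, then $h(A|B_k)\downarrow h(A|B)$.
\item[(E6)] Compact extensions have relative entropy zero.
\end{itemize}
For (E5), use (E1) and (E4) to reduce to $A=\alpha^T$, and apply martingale convergence to $H(\alpha|\bigvee_{j\geq1}T^{-j}\alpha\vee B_k)$.

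We write $A\preceq B$ if $h(A|B)=0$, and $A\approx B$ if $A\preceq B\preceq A$. By (E1) and (E2), relative entropies depend only on $\approx$-classes. If $h(A|C)<\infty$, we define the \emph{mutual information}
\[
I(A;B|C):=h(A|C)-h(A|B\vee C)\geq0 .
\]
By (E1) and (E2) it is symmetric in $A$ and $B$ when also $h(B|C)<\infty$, and
\begin{equation}\label{EqData}
I(A';B'|C)\leq I(A;B|C)\qquad\textrm{whenever $A'\preceq A\vee C$ and $B'\preceq B\vee C$.}
\end{equation}

\section{The entropy gap}\label{SecGap}

The goal of this section is the following proposition.

\begin{proposition}[Entropy gap]\label{PropGap}
There is $\kappa=\kappa(G,p)>0$ such that $h(Z|B)\geq\kappa$ for every ergodic extension $Z\to B$ which is not compact.
\end{proposition}

Together with (E6), it shows that for all factors $A,B$ of an ergodic $G$-space,
\begin{equation}\label{EqGap}
h(A|B)<\kappa\iff A\preceq B\iff A\subset\ol B .
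\end{equation}
In particular $\ol B$ is closed, by (E1), and intersections of closed factors are closed.

Let $\lambda$ be the measure on $Z\times_BZ$, and for a finite partition $\alpha$ of $Z$ let $E_\alpha$ be the set of pairs which lie in a common atom. Let $\gamma_j=\omega_{j-1}\cdots\omega_0$ be the random walk, and let $\zeta$ be an independent point with law $\lambda$. Two applications of Jensen's inequality give
\begin{equation}\label{EqRenyi}
H\Big(\bigvee_{j=1}^{n}T^{-js}\alpha\,\Big|\,B\Big)\geq-\log\bP\big(\gamma_{js}.\zeta\in E_\alpha\textrm{ for }1\leq j\leq n\big).
\end{equation}
It therefore suffices to show that, for suitable $\alpha$, this probability decays exponentially in $n$, where $s$ and the rate depend only on $G$ and $p$.

\subsection{Random walks}

\begin{proof}[Proof of Proposition \ref{PropGap} in case (RW)]
The mass which the conditional measure over $\ol B$ at $z$ gives to $\{z\}$ is an invariant function of $z$, hence constant. The constant is $0$ or of the form $1/k$, and $k\geq2$ because $Z\neq\ol B$. For a finite partition $\alpha$ put $q=\sum_{F\in\alpha}\bE(1_F|\ol B)^2$. As $\alpha$ refines to the partition into points, $\int q$ decreases to this constant. We fix $\alpha$ with $\int q\leq 0.6$.

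Let $\Pi$ be the projection of $L^2(\lambda)$ onto the invariant functions, and let $M$ be multiplication by $1_{E_\alpha}$. We have
\[
\bE(1_{E_\alpha}|\ol B\otimes\ol B)(z,z')=\sum_{F\in\alpha}\bE(1_F|\ol B)(z)\,\bE(1_F|\ol B)(z')\leq\frac{q(z)+q(z')}2 .
\]
By (F1) and ergodicity of $Z$ it follows that $\Pi1_{E_\alpha}\leq\int q\leq0.6$ almost everywhere. The Cauchy--Schwarz inequality gives $|\Pi Mf|^2\leq0.6\,\Pi|f|^2$, whence $\|M\Pi M\|=\|\Pi M\|^2\leq0.6$.

Let $Pf(\zeta)=\int f(g.\zeta)\,dp(g)$, and choose $s$ with $\rho^s\leq0.1$. Then $\|P^s-\Pi\|\leq0.1$, so $\|MP^sM\|\leq0.7$. The probability in \eqref{EqRenyi} equals $\langle(MP^sM)^{n-1}1_{E_\alpha},1_{E_\alpha}\rangle\leq0.7^{\,n-1}$. Thus $h(Z|B)\geq\frac1s\log\frac{10}7$.
\end{proof}

\subsection{Diagonal elements}

\begin{proof}[Proof of Proposition \ref{PropGap} in case (D)]
By case (RW) the factor $\ol B$ is closed. Since $h(Z|B)\geq h(Z|\ol B)$, we may assume that $B$ is closed. Then $\lambda$ is ergodic, and it gives measure zero to the diagonal because $Z\neq B$. We realize $Z$ as a compact metric space $(Z,d)$ with a continuous action.

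Let $K$ be a maximal compact subgroup of $G$. Let $\xi(g)$ be the supremum of $|\langle\pi(g)v,w\rangle|$ over all $K$-fixed unit vectors in unitary representations without non-zero invariant vectors. Since $G$ has Property (T), we have $\xi(g)\to0$ as $g\to\infty$ \cite{Cow,CHH}.

Let $N=\{u:a^{-n}ua^n\to e\}$, and let $Q$ be the parabolic subgroup of all $q$ for which $\{a^nqa^{-n}:n\geq0\}$ is bounded. Multiplication $Q\times N\to G$ is a diffeomorphism onto an open set. Fix compact identity neighbourhoods $Q_0\subset Q$ and $N_0\subset N$. There is a compact set $Q_1$ containing $a^nQ_0a^{-n}$ for all $n\geq0$. Since conjugation by $a^{-1}$ contracts a left-invariant metric on $N$, there is also a compact set $N_1$ containing all finite products of elements $a^{-i}u_ia^i$ with $u_i\in N_0$ and distinct $i\geq0$. Put
\[
S=KQ_0N_0Q_1^{-1}K\qand L=KQ_1N_1^{-1},
\]
and let $m_S$ be the normalized Haar measure on $S$.

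Let $b=a^s$, where $s\geq1$ will be chosen below. Let $r_j\in Q_0$ and $u_j\in N_0$, for $1\leq j\leq n$, be independent and distributed according to normalized Haar measures. Define $w_0=q_0=e$ and
\[
w_j=bu_jw_{j-1},\qquad q_j=br_jb^{-1}\in Q_1,\qquad g_j=q_jw_j .
\]
We need two properties of the sequence $(g_j)$.

Firstly, $g_j=bc_jg_{j-1}$ with $c_j=r_ju_jq_{j-1}^{-1}$. The product $r_ju_j$ has a bounded density on the unimodular group $G$. Hence the law of $c_j$, given all variables of smaller index, is at most $Cm_S$, where $C$ does not depend on $s$. The law of $(c_1,\dots,c_n)$ is thus at most $C^nm_S^{\otimes n}$.

Secondly, moving all powers of $b$ to the left gives $w_n=b^{n-j}v_jw_j$ with $v_j\in N_1$ for $0\leq j\leq n$. Comparing with the case $j=0$ we get $w_j=v_j^{-1}b^jv_0$, so $g_j\in Lb^jv_0$.

Let the atoms of $\alpha$ have diameter at most $\delta$, and let $E^+=L.\{(z,z'):d(z,z')\leq\delta\}$. This set is $K$-invariant, and $\lambda(E^+)\to0$ as $\delta\to0$. Let $M$ be multiplication by $1_{E^+}$ and $Pf(\zeta)=\int f(bc.\zeta)\,dm_S(c)$. Since $v_0.\zeta$ has law $\lambda$, the two properties yield
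\[
\bP\big(b^j.\zeta\in E_\alpha,\ 1\leq j\leq n\big)\leq\bP\big(g_j.\zeta\in E^+,\ 1\leq j\leq n\big)\leq C^n\langle(PM)^n1,1\rangle .
\]
As $S$ is bi-$K$-invariant, $P$ preserves the space of $K$-invariant functions, and it has norm at most $\xi(b)$ on those of mean zero. Hence $\|MPM\|\leq\lambda(E^+)+\xi(b)$ on $K$-invariant functions. Choose $s$ with $C\xi(a^s)\leq\frac14$, and then $\delta$ with $C\lambda(E^+)\leq\frac14$. The probability is then at most $C2^{1-n}$, and $h(Z|B)\geq\frac1s\log2$ by \eqref{EqRenyi}.
\end{proof}

\section{The information gap and joining rigidity}\label{SecInfo}

In this section we prove a relative version of Theorem \ref{ThmMain}. Throughout, $A$, $B$ and $C$ are factors of an ergodic $G$-space $Z$.

\subsection{The information gap}

Mutual information is a difference of two entropies, so Proposition \ref{PropGap} does not apply to it directly. We shall bound it from below by the last non-zero term of a decreasing sequence of relative entropies.

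\begin{proposition}[Information gap]\label{PropInfo}
Suppose that $C$ is closed and $h(A|C)<\infty$. If $I(A;B|C)<\kappa$, then $A\perp_CB$.
\end{proposition}

\begin{proof}
Replacing $A$ by $\ol{A\vee C}$ and $B$ by $B\vee C$ does not change the hypotheses. So we assume that $A$ is closed and $C\subset A\cap B$. Let $D=\Cb(B/A)$. The countable relative power of $Z$ over $A$ is ergodic. Let $B_1,B_2,\dots$ be the copies of $B$ in it, and put
\[
F_k=C\vee B_1\vee\dots\vee B_k\qand d_k=h(D|F_k)\qquad(k\geq0).
\]
Since $C\subset D\subset A$, these numbers are finite, and $d_k\downarrow0$ by Lemma \ref{LemCb} and (E5). We claim that
\begin{equation}\label{EqConcave}
d_k-d_{k+1}\leq d_0-d_1\leq I(A;B|C).
\end{equation}
The second inequality is a case of \eqref{EqData}. For the first, let $\beta$ be a finite partition in $B_{k+1}$. Since $B_{k+1}\perp_DF_k$, symmetry of mutual information and (E3) give
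\begin{align*}
I(D;\beta^T|F_k)&=h(\beta^T|F_k)-h(\beta^T|D\vee F_k)\\
&\leq h(\beta^T|C)-h(\beta^T|D)=I(D;\beta^T|C).
\end{align*}
Let $\beta$ increase to $B_{k+1}$. By (E5) the left-hand side tends to $d_k-d_{k+1}$, and the right-hand side tends to $I(D;B_{k+1}|C)=d_0-d_1$. This proves \eqref{EqConcave}.

By \eqref{EqGap}, each $d_k$ is either $0$ or at least $\kappa$. If $d_0>0$, there is thus a last index $k$ with $d_k>0$, and for this index $d_k-d_{k+1}\geq\kappa$. This contradicts \eqref{EqConcave}. Hence $D\subset\ol C=C$, and $A\perp_CB$ by Lemma \ref{LemCb}.
\end{proof}

\begin{corollary}\label{CorIndep}
If $A$ is weakly mixing and $h(A|B)=h(A)<\infty$, then $A$ and $B$ are independent.
\end{corollary}

\begin{proof}
Let $C$ be the closure of the trivial factor. Then $I(A;B|C)=0$, so $A\perp_CB$. Since $L^2(C)$ is spanned by finite-dimensional subrepresentations, $A$ is independent of $C$. Hence $\bE(f|B\vee C)=\bE(f|C)=\int f$ for all $f\in L^2(A)$.
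\end{proof}

\subsection{Relative independence}

\begin{theorem}[Joining rigidity, general form]\label{ThmRel}
Suppose that $C\subset A\cap B$ and $h(A|C)<\infty$, and let $W=\ol A\cap\ol B$. Then $\ol A\perp_W\ol B$. Consequently,
\begin{equation}\label{EqModular}
\Cb(A/\ol B)\subset\ol A\qand h(W|C)=I(A;B|C).
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $A$ and $B$ are closed. Let $Z_1,Z_2,\dots$ be copies of $Z$. Let $W_0$ be the copy of $A$ in $Z_1$. For $m\geq1$ let $W_m\subset Z_m$ be the copy of $B$ if $m$ is odd and of $A$ if $m$ is even, and identify it with the corresponding factor of $Z_{m+1}$. Define
\[
Z^{(1)}=Z_1\qand Z^{(m+1)}=Z^{(m)}\times_{W_m}Z_{m+1}.
\]
By induction, $Z^{(m)}$ is ergodic and $W_m$ is closed in $Z^{(m)}$. Indeed, if $Z^{(m)}\to W_m$ is weakly mixing, then so is $Z^{(m+1)}\to Z_{m+1}$, and hence so is its composition with $Z_{m+1}\to W_{m+1}$.

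The factors $W_m$ all contain $C$, and they form a Markov chain. In particular
\begin{equation}\label{EqMarkov}
W_0\perp_{W_m}W_{m+1}.
\end{equation}
Put $e_m=h(W_0|W_m)\leq h(A|C)$. By \eqref{EqMarkov} and (E3),
\[
I(W_0;W_m|W_{m+1})=e_{m+1}-e_m .
\]
As $(e_m)$ is bounded, this is smaller than $\kappa$ for some $m\geq1$. For this $m$, Proposition \ref{PropInfo}, applied in $Z^{(m+1)}$, gives $W_0\perp_{W_{m+1}}W_m$. Combining this with \eqref{EqMarkov}, we obtain
\begin{equation}\label{EqStable}
\bE(f|W_m)=\bE(f|W_m\vee W_{m+1})=\bE(f|W_{m+1})\qquad\textrm{for all }f\in L^2(W_0).
\end{equation}

Let $E_A$ and $E_B$ be the conditional expectations on $L^2(Z)$, and consider the positive operator $S=E_AE_B|_{L^2(A)}$. For every $j\geq1$, the function $\bE(f|W_j)$ is the copy of $\cdots E_BE_AE_Bf$, with $j$ alternating projections. Its squared norm is $\langle S^jf,f\rangle$. Thus \eqref{EqStable} implies $S^m=S^{m+1}$, and by the spectral theorem $S$ is an orthogonal projection.

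Since $\langle Sf,f\rangle=\|E_Bf\|^2$, the range of $S$ is $L^2(A)\cap L^2(B)=L^2(W)$, and $E_B$ vanishes on the kernel of $S$. So $E_Bf=E_Wf$ for all $f\in L^2(A)$. This means that $A\perp_WB$, and it gives the first part of \eqref{EqModular}. Finally, by (E3) and (E1),
\[
I(A;B|C)=h(A|C)-h(A|W)=h(W|C).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Apply Theorem \ref{ThmRel} to $Z=(X\times Y,\lambda)$, with $C$ trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorDisjoint}]
If $X$ and $Y$ are not disjoint, then some ergodic joining is not the product. By Corollary \ref{CorIndep} and \eqref{EqModular}, the factor $\ol X\cap\ol Y$ of this joining has positive entropy, so it is not compact. Conversely, let $W$ be a non-compact common factor of ergodic compact extensions $X'$ and $Y'$. Almost every ergodic component of $X'\times_WY'$ is a joining over $W$. In it we have $h(X)-h(X|Y)\geq h(W)\geq\kappa$ by \eqref{EqData}, so $X$ and $Y$ are not independent.
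\end{proof}

\begin{remark}\label{RemSharp}
Let $\Gamma$ be countably infinite. Let $x,n\in(\bZ/2)^\Gamma$ be independent Bernoulli processes with parameters $\frac12$ and $\frac14$, and let $X$ and $Y$ be the factors generated by $x$ and $x+n$. Both are closed, and $E_Y$ has norm $\frac12$ on the functions of mean zero in $L^2(X)$. So $X\cap Y$ is trivial although $X$ and $Y$ are dependent. For Kazhdan groups $\Gamma$ this shows that finite entropy is needed in Theorem \ref{ThmMain}, and for $\Gamma=\bZ$ it shows that Property (T) is needed.

Next let $\SL_3(\bZ)$ act on $Z=\bT^3\otimes\bZ^2$. Let $X$ and $Y$ be the quotients of $Z$ by two finite subgroups which generate the commuting group $\SL_2(\bZ)$. Since this group acts ergodically, $X\cap Y$ is trivial, and $X$ and $Y$ are dependent since $Z\to X$ is finite-to-one. So one cannot replace $\ol X\cap\ol Y$ by $X\cap Y$.
\end{remark}

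\section{Factors and the internal group}\label{SecInternal}

In this section we prove Theorems \ref{ThmFactors} and \ref{ThmInternal}. Both use that, by (E4) and \eqref{EqGap}, a factor of finite entropy which is approximately contained in $B$ is contained in $\ol B$.

\subsection{Closed factors}

\begin{proof}[Proof of Theorem \ref{ThmFactors}]
The closed factors form a lattice with operations $A\cap B$ and $\ol{A\vee B}$. By \eqref{EqGap}, entropy increases by at least $\kappa$ along every proper inclusion, which bounds the length. By Theorem \ref{ThmRel} we have $E_AE_B=E_{A\cap B}$ and
\[
h(A\cap B)+h(\ol{A\vee B})=h(A)+h(B).
\]
A lattice which admits a strictly increasing function with this property is modular.

Suppose that there are uncountably many closed factors. Then uncountably many of them have their entropies in one interval of length less than $\kappa$. The strong operator topology on projections is separable and metrizable, so this family contains factors $A_n\neq A$ with $E_{A_n}\to E_A$. Then $H(\alpha|A_n)\to0$ for every finite partition $\alpha$ in $A$. By (E4) and \eqref{EqGap} we have $A\subset A_n$ for large $n$. But then $h(A_n|A)=h(A_n)-h(A)<\kappa$, so $A_n=A$, a contradiction.
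\end{proof}

\subsection{The universal compact extension}

\begin{lemma}\label{LemUniversal}
Every ergodic $G$-space $(X,\mu)$ has an ergodic extension $\wh X=X\times_cK$, with $K$ a compact metrizable group, which has no proper ergodic compact extension.
\end{lemma}

\begin{proof}
Let $p$ and $\rho$ be as in (RW). Two cocycles $c,c':G\times X\to U(d)$ define a unitary representation on $L^2(X,M_d(\mathbb C))$, with the Hilbert--Schmidt norm, by
\[
(\pi(g^{-1})F)(x)=c'(g,x)^{-1}F(g.x)c(g,x).
\]
If $\|c-c'\|_{L^2(p\otimes\mu)}<(1-\rho)\sqrt d$, then the constant function $F=\mathrm{Id}$ satisfies $\|\pi(p)^*F\|>\rho\|F\|$. So $\pi$ has a non-zero invariant vector, i.e.\ there is a non-zero intertwiner between $c$ and $c'$. If both cocycles are irreducible, then they are cohomologous by Schur's lemma. As $L^2(p\otimes\mu)$ is separable, there are only countably many classes of irreducible finite-dimensional unitary cocycles.

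Apply (F3) to the product of a system of representatives, and let $\wh X$ be the resulting ergodic skew product. Every finite-dimensional unitary cocycle over $X$ is cohomologous to a sum of irreducible ones, so it becomes a coboundary over $\wh X$.

Let $X'\to\wh X$ be an ergodic compact extension. By \eqref{EqGap} the extension $X'\to X$ is compact, say $X'=X\times_{c'}K'/M$. Embed $K'$ into a countable product $K''$ of unitary groups. There is a measurable map $\phi:\wh X\to K''$ with $c'(g,x)=\phi(g.z)\phi(z)^{-1}$ for $z\in\wh X$ above $x$. If $z$ denotes the image of $(x,kM)\in X'$, then $\phi(z)^{-1}kM\in K''/M$ is an invariant function on $X'$, hence constant. So $kM$ is a function of $z$, and $X'=\wh X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmInternal}]
The first assertion is Lemma \ref{LemUniversal}. Every ergodic joining of $X$ and $Y$ lifts to an ergodic joining of $\wh X$ and $\wh Y$: extend it relatively independently and take an ergodic component.

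(ii) In such a lift both $\wh X$ and $\wh Y$ are closed, and $h(\wh X)=h(X)<\infty$. By Theorem \ref{ThmRel} the lift is the relative product over the closed factor $\wh X\cap\wh Y$. Conversely, these relative products are ergodic by (F2).

(i) Let $\wh\mu$ be the measure on $\wh X$. Choose a finite partition $\alpha$ of $\wh X$ with $h(\wh X|\alpha^T)<\kappa/2$, and regard it as a map to a finite set. By Fano's inequality there is $\delta>0$ such that any two random variables with values in this set which differ with probability at most $\delta$ have conditional entropies less than $\kappa/2$. We show that the closed identity neighbourhood
\[
V=\big\{\sigma\in H:\wh\mu\{z:\alpha(z)\neq\alpha(\sigma z)\}\leq\delta\big\}
\]
is compact.

Realize $\wh X$ as a compact metric space with a continuous action, and let $\sigma_n\in V$. After passing to a subsequence, their graph joinings $\lambda_n$ converge weakly to a joining $\lambda$. Since the marginals are fixed, they converge on all measurable rectangles. Let $P$ be the averaging operator of a measure as in (RW). For continuous $f$, the inequality $\|Pf-\lambda_n(f)\|_{L^2(\lambda_n)}\leq\rho\|f\|_{L^2(\lambda_n)}$ passes to the limit, so $\lambda$ is ergodic (cf.\ \cite{GW}). By (E4) and the choice of $\delta$, each coordinate has entropy less than $\kappa$ relative to the other. By \eqref{EqGap} and Lemma \ref{LemUniversal}, $\lambda$ is the graph of some $\sigma\in H$, and then $\sigma_n\to\sigma$. Thus $H$ is locally compact.

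By ergodicity, $K$ consists exactly of the elements of $H$ which induce the identity on $X$. The graph of an element of $\Aut_G(X)$ lifts to an ergodic self-joining of $\wh X$ with zero entropy over each coordinate, hence to the graph of an element of $H$, and this element normalizes $K$. So $N_H(K)\to\Aut_G(X)$ is a continuous surjective homomorphism of Polish groups with kernel $K$, and the open mapping theorem completes the proof.
\end{proof}

\section{Pairwise independent joinings}\label{SecAffine}

In this section we prove Theorem \ref{ThmAffine}. From a pairwise independent joining we extract three factors, any two of which determine the third up to a compact extension. We then remove the compact ambiguity by enlarging the base, and finally construct the group.

\subsection{Basic setup}

All factors lie in an ergodic ambient space, which we enlarge as needed. Entropies are not affected by this.

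\begin{definition}
A \emph{triangle} over $B$ is a triple $(A,U,V)$ of factors containing $B$ such that, for some $0<\delta<\infty$, each of them has entropy $\delta$ relative to $B$, while any two of them, and all three together, have entropy $2\delta$ relative to $B$.
\end{definition}

Let $B\subset Z$, and let $B'\supset B$ be a factor of an ergodic extension of $Z$. We call $B'$ \emph{generic} if $h(E|B')=h(E|B)$ for all factors $E\subset Z$ with $h(E|B)<\infty$. A \emph{modification} of a triangle $(A,U,V)$ in $Z$ is a triple $(A',U',V')$ of factors containing a generic $B'$ such that
\[
A'\approx A\vee B',\qquad U'\approx U\vee B',\qquad V'\approx V\vee B'.
\]
It is a triangle over $B'$ with the same $\delta$.

\begin{lemma}\label{LemQuad}
Let $(A,U,V)$ be a triangle over $B$ in $Z$. In the countable relative power of $Z$ over $\ol U$, let $(A_i,U,V_i)$, $i\geq0$, be its copies, where $i=0$ is the original. For $i\geq1$ put $C_i=\ol{A\vee A_i}\cap\ol{V\vee V_i}$. Then
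\[
A\vee C_i\approx A\vee A_i\qand V\vee C_i\approx V\vee V_i\approx V_i\vee C_i ,
\]
and both $A_1$ and $\bigvee_iC_i$ are generic.
\end{lemma}

\begin{proof}
By (E1) and (E3) we have $h(A_1\vee\dots\vee A_n|Z)=n\delta$. The join of any three of $A,V,A_i,V_i$, or of all four, is $\approx A\vee U\vee A_i$, so it has entropy $3\delta$ relative to $B$. By subadditivity any two of them have entropy $2\delta$. Now \eqref{EqModular} gives $h(C_i|B)=\delta$. Moreover $I(C_i;A|B)\leq I(V\vee V_i;A|B)=0$, so $h(A\vee C_i|B)=2\delta$. As $A\vee C_i\preceq A\vee A_i$, these two factors are equivalent. The other equivalences follow in the same way.

Let $F=C_1\vee\dots\vee C_n$. Then $h(F|Z)=h(A_1\vee\dots\vee A_n|Z)=n\delta\geq h(F|B)$. Hence $I(E;F|B)=I(F;E|B)=0$ for every $E\subset Z$ with $h(E|B)<\infty$. By (E5), $\bigvee_iC_i$ is generic. The same argument applies to $F=A_1$.
\end{proof}

\subsection{Removing the compact ambiguity}

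\begin{lemma}\label{LemExact}
Every triangle can be turned, by two successive modifications, into a triangle $(A,U,V)$ over a closed factor such that $A\vee U=A\vee V$.
\end{lemma}

\begin{proof}
\emph{Step 1: we arrange that $V\subset A\vee U$.} In the notation of Lemma \ref{LemQuad}, let
\[
F=A\vee U\vee V_1\vee C_1\qand V^*=\Cb(V/F).
\]
We claim that $V^*\approx V$. By Lemma \ref{LemCb} and (E3) we have $h(V|V^*)=h(V|F)=0$. For the converse, take a typical ergodic component of the countable relative power of the ambient space over $F$. It is a joining over $F$ of copies of the ambient space, and it contains copies $V=V^{(0)},V^{(1)},\dots$ of $V$ with $V^*\subset\bigvee_jV^{(j)}$. Each copy satisfies $V^{(j)}\preceq A\vee U$ and $V^{(j)}\preceq V_1\vee C_1$. So by \eqref{EqData},
\[
h(V^{(j)}|V)\leq I(V_1\vee C_1;A\vee U|V)=h(V_1|V)-h(V_1|A\vee U)=\delta-\delta=0 .
\]
This proves the claim. Hence
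\[
(A\vee C_1\vee A_1,\ \ U\vee V_1\vee A_1,\ \ V^*\vee A_1)
\]
is a modification over $A_1$. Since $V^*\subset F$, its third member is contained in the join of the other two.

\emph{Step 2.} Assume that $V\subset A\vee U$. We may replace $U$ by $\ol U$. Let $U^*=\Cb(A\vee V/U)$, so that $(A\vee V)\perp_{U^*}U$. Then $V\perp_{A\vee U^*}U$, and therefore $V\subset A\vee U^*$. Also $h(U|U^*)=h(U|U^*\vee A\vee V)=0$. Apply Lemma \ref{LemQuad} to this triangle, let $B'$ be the closure of $\bigvee_iC_i$, and put
\[
A'=B'\vee\bigvee_{i\geq0}A_i,\qquad U'=B'\vee U^*,\qquad V'=B'\vee\bigvee_{i\geq0}V_i .
\]
By Lemma \ref{LemQuad} this is a modification. We have $V_i\subset A_i\vee U^*$ for all $i$, and $U^*\subset\bigvee_i(A_i\vee V_i)$ by Lemma \ref{LemCb}. Thus $A'\vee U'=A'\vee V'$.
\end{proof}

\subsection{Construction of the group}

\begin{proposition}\label{PropGroup}
Let $(A,U,V)$ be a triangle over a closed factor $B$ with $A\vee U=A\vee V$. Then $U\to B$ is affine.
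\end{proposition}

\begin{proof}
The factors $A,U,V$ are weakly mixing extensions of $B$, and by Proposition \ref{PropInfo} they are pairwise independent over $B$. The fibers of $U$ and $V$ over $B$ are non-atomic, and we identify them measurably with $[0,1]$. Let $\mathcal A$ be the Polish group of pmp automorphisms of $[0,1]$. For almost every point $t$ of $A$, the conditional law of the fiber coordinates $(u,v)$ has Lebesgue marginals, and each coordinate determines the other. So this law is the graph of some $\phi_t\in\mathcal A$.

\emph{Step 1: a compact group.} Consider the ergodic space $A\times_BA\times_BU$, with coordinates $(t,t',u)$ over $b\in B$. From now on $A$ denotes the first copy. Put
\[
\psi=\phi_{t'}^{-1}\phi_t\qand u'=\psi(u).
\]
An element $g\in G$ conjugates $\psi$ by the map $U_b\to U_{g.b}$ which it induces. Hence $(b,\psi)$ generates a factor $\Psi$, and $(b,u')$ generates a factor $U'$ isomorphic to $U$ over $B$. Since $(t',u',\phi_t(u))$ has the law of the original triple and $U\perp_BV$, we have $U'\perp_B(A\vee U)$.

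The conditional law of $(u,u')$ given the closed factor $A\times_BA$ is the graph of $\psi$. By \eqref{EqModular} it follows that $\Psi\preceq U\vee U'$. Since $\Psi\perp_BU$ and $U'\subset\Psi\vee U$, we get
\[
h(\Psi|B)=h(\Psi|U)\leq h(U'|U)=\delta=h(U'|A\vee U)\leq h(\Psi|A).
\]
So $I(\Psi;A|B)=0$, and $\Psi\perp_BA$ by Proposition \ref{PropInfo}.

Let $\nu_b$ and $\eta_b$ be the conditional laws of $\psi$ and of $\phi_{t'}^{-1}$ given $b$. The last independence says that $\eta_b\phi_t=\nu_b$ for almost every $t$ over $b$. Thus $\nu_b\phi_{t'}^{-1}\phi_t=\eta_b\phi_t=\nu_b$ almost surely, so $\nu_b$ is carried by the closed subgroup
\[
K_b=\{k\in\mathcal A:\nu_bk=\nu_b\}.
\]
If $L\subset\mathcal A$ is compact with $\nu_b(L)>\frac12$, then $K_b\subset L^{-1}L$. Hence $K_b$ is compact with Haar measure $\nu_b$. The family $(\nu_b)$ is measurable and equivariant, and $K_b$ acts ergodically on the fiber because $U'\perp_BU$.

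\emph{Step 2: commutativity.} The extension $\Psi\to B$ is weakly mixing and has finite entropy. Consider its fourth relative power, with coordinates $k,k_1,k_2,m\in K_b$. Let $E$ be the factor generated by $(b,k_1m,k_2kmk^{-1})$. It has finite entropy over $B$, and it is independent over $B$ of the factor $\Psi_1$ generated by $(b,k)$. Therefore $h(\Psi_1\cap\ol E|B)=h(\Psi_1\cap\ol E|E)=0$, and so $\Psi_1\cap\ol E=B$.

Given the closed factor generated by $(b,k,k_1,k_2)$, the conditional law of $E$ is the Haar measure on a left coset of the group $\{(m,kmk^{-1}):m\in K_b\}$. By \eqref{EqModular} this law is $\ol E$-measurable. It determines the Haar measure of that group, and hence the value of
\[
\Phi(b,k)=\int d(m,kmk^{-1})\,d\nu_b(m),
\]
where $d$ is a bounded compatible metric on $\mathcal A$. So $\Phi$ is measurable with respect to $\Psi_1\cap\ol E=B$. For almost every $b$, the continuous function $\Phi(b,\cdot)$ on $K_b$ is thus constant, and it vanishes at the identity. Hence $K_b$ is abelian.
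\end{proof}

\subsection{Proof of Theorem \ref{ThmAffine}}

(i) $\Rightarrow$ (ii). Passing to a minimal dependent subfamily, we obtain a joining of copies $X_1,\dots,X_r$ of $X$, with $r\geq3$, which is not the product and in which any $r-1$ copies are independent. Since $X^{r-1}$ is ergodic, some ergodic component has the same properties, so we assume that the joining is ergodic. Write $h_o=h(X)$. By Corollary \ref{CorIndep},
\[
\delta:=rh_o-h(X_1\vee\dots\vee X_r)>0 .
\]
Let $B=X_4\vee\dots\vee X_r$, which is trivial if $r=3$. For $i,j\leq3$ let $Y_i=\ol{X_i\vee B}$ and $Y_{ij}=\ol{Y_i\vee Y_j}$, and put
\[
U=Y_1\cap Y_{23},\qquad V=Y_2\cap Y_{13},\qquad A=Y_3\cap Y_{12}.
\]
We compute entropies relative to $B$ by \eqref{EqModular}. Each of $A,U,V$ has entropy $\delta$. Any two have entropy $2\delta$, since $I(Y_i;Y_j|B)=0$. The factor $Y_{12}\cap Y_{13}$ has entropy $h_o+\delta$ and contains $Y_1$. So $Y_{12}\cap Y_{13}\cap Y_{23}$ has entropy $(h_o+\delta)+2h_o-(3h_o-\delta)=2\delta$, and it contains $A$, $U$ and $V$. Thus we have a triangle over $B$ with
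\[
U\preceq X_1\vee B\qand h(X_1|B)=h_o .
\]
Both properties are preserved by modifications. By Lemma \ref{LemExact} and Proposition \ref{PropGroup} we may therefore assume in addition that $U\to B$ is affine. By Corollary \ref{CorIndep} we have $X_1\vee B\cong B\times X$, and $X_1\vee U$ is a compact extension of this space. Since $h(U|B)=\delta>0$, the factor $W=U$ is as required.

(ii) $\Rightarrow$ (i). Let $Z$ be the given compact extension. We have $h(X)-h(X|W)=h(W|B)>0$, so there is a bounded real function $f$ on $X$ of mean zero with $F:=\bE(f|W)\neq0$. Sample $b\in B$, then independently $w\in W_b$ and $k\in K_b$. Lift $w$ and $kw$ independently to $Z$, and let $x$ and $y$ be the $X$-coordinates of the lifts. Then $x$, $y$ and $z=(b,k)$ form a pairwise independent joining. The function
\[
\bE\big(f(x)f(y)\,|\,b,k\big)=\int_{W_b}F(w)F(kw)\,dw
\]
is continuous in $k$, and it is positive at $k=e$ for a set of $b$ of positive measure. Hence $\Theta(y,z):=\bE(f(x)|y,z)$ is not zero.

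We finish with the usual Cauchy--Schwarz argument. Take independent copies $y_0,y_1$ of $y$ and $z_0,z_1$ of $z$. Given these, sample four points $x_{ij}$ independently, where $x_{ij}$ has the conditional law of $x$ at $(y_i,z_j)$. This self-joining of $X$ is pairwise independent, because $x$ is independent of $y$ and of $z$. It is not the product, since
\[
\bE\prod_{i,j}f(x_{ij})=\iint\Big(\int\Theta(y,z_0)\Theta(y,z_1)\,dy\Big)^2dz_0\,dz_1>0 .
\]
This finishes the proof. \qed

\section{Applications}\label{SecApplications}

We now verify the entropy hypothesis in the examples from the introduction and return to cross sections.

\subsection{Smooth actions and hulls}

Let $G$ act continuously on a compact metric space $X$. Suppose that there is $D<\infty$ such that, for all $\eps>0$ and $n\geq1$, the space $X$ is covered by $O_\eps(e^{Dn})$ sets $E$ with
\begin{equation}\label{EqCover}
\operatorname{diam}(g.E)\leq\eps\qquad\textrm{for all $g\in(\supp p)^j$ and $0\leq j\leq n$}.
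\end{equation}
Then every fiber of $\Omega\times X\to\Omega$ has topological entropy at most $D$. By the relative variational principle \cite{LW}, we have $h(X)\leq D$ for every invariant probability measure. The assumption holds if $X$ has finite upper box dimension and the elements of $\supp p$ act with a common Lipschitz constant $\ell\geq1$, since sets of diameter $\eps\ell^{-n}$ satisfy \eqref{EqCover}. This covers all $C^1$-actions on compact manifolds.

\begin{proof}[Proof of Theorem \ref{ThmHull}]
Every element of the hull is of the form $t.P$, where $t$ lies in a fixed compact set and $e\in P\in\Omega_{P_o}$. By polynomial complexity there are at most $e^{O(R)}$ possibilities for $P\cap B_R$. There is a constant $c$ such that every $g$ as in \eqref{EqCover} lies in $B_{cn}$ and satisfies $\|\operatorname{Ad}g\|\leq e^{cn}$. Since
\[
gt'.P'=(gt't^{-1}g^{-1}).(gt.P'),
\]
the points $gt.P$ and $gt'.P'$ are $\eps$-close if $P$ and $P'$ agree on $B_{cn+R_\eps}$ and $t't^{-1}\in B_{\delta_\eps e^{-cn}}$, for suitable $R_\eps,\delta_\eps>0$. This gives a cover as above, with $D$ independent of $\eps$. So the hull has finite entropy, and Theorem \ref{ThmMain} applies. If an ergodic joining is not the product, then the common factor provided by that theorem is non-trivial.
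\end{proof}

\subsection{Intersection measures}

Let $G$ be non-discrete; it is unimodular by Property (T). Let $X_1$ and $X_2$ be Polish spaces with continuous $G$-actions, ergodic invariant probability measures and separated cross sections $Z_1$ and $Z_2$. Following \cite{BHK}, the cross sections are \emph{commensurable} if the intersection space $X^{[2]}=G.(Z_1\times Z_2)$ is a separated cross section for the action of $G$ on each single coordinate. By \cite[Theorem 1.8]{BHK}, the normalized intersection measure is then a joining carried by $X^{[2]}$.

\begin{corollary}
Suppose that $Z_1$ and $Z_2$ are commensurable and that $X_1$ is weakly mixing of finite entropy. Then almost every ergodic component of the intersection measure is the image of a relative product $\wh X_1\times_W\wh X_2$ with $h(W)\geq\kappa$.
\end{corollary}

\begin{proof}
By separatedness, $X^{[2]}$ has infinitely many disjoint translates in the first coordinate, so it is null for the product measure. Hence almost every ergodic component is a joining other than the product. Now apply Theorem \ref{ThmInternal}, Corollary \ref{CorIndep}, \eqref{EqModular} and \eqref{EqGap}.
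\end{proof}

\subsection{Invariant measures on compact abelian groups}

Finally, Theorem \ref{ThmMain} classifies the invariant measures of the basic affine examples.

\begin{corollary}
Let $G$ act continuously by affine maps on a compact metrizable abelian group $K$. Suppose that the linear part of the action is weakly mixing and of finite entropy for the Haar measure $m$. Then for every ergodic invariant probability measure $\mu$, the conditional measures $\mu_c$ over the maximal compact factor $C$ of $(K,\mu)$ are Haar measures on cosets of closed subgroups. In particular, if $\mu$ is weakly mixing, then it is itself such a Haar measure.
\end{corollary}

\begin{proof}
Let $(x,y)$ have law $\mu\otimes m$, where $G$ acts on $y$ by the linear part. Let $A$ and $B$ be the factors generated by $y$ and $x+y$. The ambient space is the direct product of $(K,\mu)$ with either of them, so $\ol A=A\vee C$ and $\ol B=B\vee C$. For a character $\chi$ of $K$ we compute
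\[
E_{\ol A}E_{\ol B}\,\chi(y)=|\mu_c(\chi)|^2\chi(y).
\]
The operator $E_{\ol A}E_{\ol B}$ commutes with $L^\infty(C)$, and by Theorem \ref{ThmRel} it is a projection. Hence $|\mu_c(\chi)|\in\{0,1\}$ for all $\chi$ and almost all $c$. This property characterizes Haar measures on cosets.
\end{proof}

\end{document}
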